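\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{oldtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\R}{\mathrm R}
\newcommand{\Rt}{\widetilde{\mathrm R}}
\newcommand{\IK}{\mathit{IK}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\geom}{\mathrm{geom}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\git}{/\!/}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\End}{End}
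\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}

\title{\bf Higher algebraic $K$-theory of reductive group actions\\ with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decompose the rational equivariant $K$-theory of a smooth complex variety with a reductive group action admitting a good quotient, with no condition on the stabilizers. The summands are attached to the fixed loci of topologically cyclic subgroups, and are expressed through the intersection $K$-theory of the quotients of these loci.

A flag variety reduces the existence of a decomposition to the case of finite stabilizers. The multiplicities are then read off from null cones.
\end{abstract}

\tableofcontents

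\section{Introduction}

Our aim is to extend the decomposition theorem of Vezzosi and Vistoli \cite{VV} to actions whose stabilizers may have positive dimension. We work over $\C$. All $K$-groups, Chow groups and representation rings are tensored with $\Q$.

Let a linear algebraic group $G$ act on a smooth variety $X$. For a cyclic subgroup $\sigma\subseteq G$ of order $n$, let $\Rt(\sigma)$ be the factor $\Q(\zeta_n)$ of the representation ring $\R(\sigma)$, and put $w_G(\sigma)=\mathrm N_G(\sigma)/\mathrm C_G(\sigma)$. Write $K_*(X,G)_\geom$ for the localization of $K_*(X,G)$ at the augmentation ideal of $\R(G)$. In our setting the main result of \cite{VV} reads as follows; see also \cite{Vi} for finite groups and \cite{To} for Deligne--Mumford stacks.

\begin{oldtheorem}[Vezzosi--Vistoli]
If the stabilizers are finite, restriction to the fixed loci gives an isomorphism
\[
K_*(X,G)\simeq\prod_\sigma\bigl(K_*(X^\sigma,\mathrm C_G(\sigma))_\geom\otimes\Rt(\sigma)\bigr)^{w_G(\sigma)},
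\]
where $\sigma$ runs over the conjugacy classes of cyclic subgroups with $X^\sigma\ne\emptyset$.
\end{oldtheorem}

The geometric part is meant to be the $K$-theory that the quotient would have if it were smooth. So the theorem expresses the $K$-theory of a stack through finitely many ordinary spaces.

The hypothesis excludes most actions of geometric invariant theory, such as those defining moduli of semistable bundles or of quiver representations. Without it there is no splitting of this kind over $\R(G)$. If $G$ is connected and $X$ is a representation, then $K_0(X,G)=\R(G)$ is a domain, however complicated the quotient $X\git G$ may be. The localization theorems of Thomason \cite{Th2} and of Edidin and Graham \cite{EG} still apply, but they describe $K_*(X,G)$ at one prime of $\R(G)$ at a time.

For singular cohomology much is known. Kinjo \cite{Kin} proved that good moduli maps satisfy the decomposition theorem. When the normal spaces to the closed orbits satisfy a self-duality condition, the summands are given by the cohomological integrality theorems of \cite{MR,Hen,BDIKP,HK}. On the categorical side there are the semiorthogonal decompositions of \cite{SVdB,BPT}. For symmetric stacks P\u adurariu \cite{P1} split a summand off algebraic $K$-theory and proposed it as an intersection $K$-theory; see \cite{P2} for another approach. For symmetric quivers, P\u adurariu and Toda \cite{PT} computed the topological $K$-theory of the semiorthogonal components. Here we decompose the whole of higher algebraic $K$-theory, and we need no self-duality.

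Two ingredients of the theorem above have to be changed. The first is the class of subgroups. We call a closed subgroup $\sigma\subseteq G$ \emph{monogenic} if it is diagonalizable and $\sigma/\sigma^\circ$ is cyclic. Let $\sigma^\gen$ be the union of the components that generate $\sigma/\sigma^\circ$, and let $\Rt(\sigma)$ be the image of $\R(\sigma)$ in the ring of functions on $\sigma^\gen$. If $\sigma\simeq\Gm^r\times\mu_n$, then
\[
\Rt(\sigma)\simeq\Q(\zeta_n)[t_1^{\pm1},\dots,t_r^{\pm1}].
\]
Suppose that $G$ is reductive, possibly disconnected, and that $X$ has a good quotient $M=X\git G$. A \emph{sector} is a pair $(\sigma,F)$, where $\sigma$ is monogenic and $F$ is a connected component of $X^\sigma$. Let $C_{\sigma,F}$ and $N_{\sigma,F}$ be the stabilizers of $F$ in $\mathrm C_G(\sigma)$ and $\mathrm N_G(\sigma)$. Put
\[
M_{\sigma,F}=F\git C_{\sigma,F},\qquad w_{\sigma,F}=N_{\sigma,F}/C_{\sigma,F}.
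\]
The group $w_{\sigma,F}$ is finite, and the variety $M_{\sigma,F}$ is irreducible and finite over $M$. The sector is \emph{essential} if $C_{\sigma,F}/\sigma$ has a closed orbit in $F$ with finite stabilizer. Let $\mathcal C(X,G)$ be a set of representatives for the conjugacy classes of essential sectors.

The second ingredient is the substitute for the geometric part. For an irreducible good quotient $Z$ of a smooth variety we construct a relative Chow motive over $Z$ whose realization is the intersection complex. We call its $K$-theory the \emph{intersection $K$-theory} $\IK_*(Z)$. It depends only on $Z$. It is $K_*(Z)$ if $Z$ is smooth, and it is $K_*(X,G)_\geom$ if $Z=X\git G$ and the stabilizers are finite.

\begin{maintheorem}
Let a reductive group $G$ act on a smooth variety $X$, with a quasi-projective good quotient $M$. Then $\mathcal C(X,G)$ is finite, and the following hold.
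\begin{enumerate}
\item[(a)] There is an isomorphism
\[
K_*(X,G)\simeq\bigoplus_{(\sigma,F)\in\mathcal C(X,G)}\bigl(\IK_*(M_{\sigma,F})\otimes\Rt(\sigma)\bigr)^{w_{\sigma,F}}.
\]
It is induced by correspondences over $M$, and it remains an isomorphism after any \'etale base change on $M$.
\item[(b)] There are nonzero $w_{\sigma,F}$-stable $\R(G)$-submodules $J_{\sigma,F}\subseteq\Rt(\sigma)$, finite filtrations of the $\IK_*(M_{\sigma,F})$, and a finite filtration of $K_*(X,G)$ by $\R(G)$-submodules, such that
\[
\gr K_*(X,G)\simeq\bigoplus_{(\sigma,F)\in\mathcal C(X,G)}\bigl(\gr\IK_*(M_{\sigma,F})\otimes J_{\sigma,F}\bigr)^{w_{\sigma,F}}
\]
as $\R(G)$-modules.
\end{enumerate}
\end{maintheorem}

The precise meaning of the last sentence of (a) is given in Theorem~\ref{main}. The modules in (b) are explicit. Take a general point of $F$, with stabilizer $H\subseteq G$, and let $V$ be the sum of the nontrivial irreducible constituents of the normal space to its orbit. The classes of sheaves supported on the null cone of $V$ form an ideal in $K_0(V,H)=\R(H)$, and $J_{\sigma,F}$ is the image of this ideal in $\Rt(\sigma)$.

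For example, let $\Gm$ act on $\A^{a+b}$ with $a\ge1$ weights equal to $1$ and $b\geq 1$ weights equal to $-1$. There are two essential sectors. The origin contributes the ideal $\bigl((1-t)^{\min(a,b)}\bigr)$ of $\Q[t^{\pm1}]$. The trivial subgroup contributes the intersection $K$-theory of the cone over $\mathbb P^{a-1}\times\mathbb P^{b-1}$, which accounts for the quotient ring.

For the stack of semistable bundles on a curve, the Main Theorem gives a formula of Poincar\'e--Birkhoff--Witt type for all the higher $K$-groups (Corollary~\ref{bundles}). It also shows that $K_*(X,G)$, although not finitely generated, has finitely many associated primes and satisfies a Krull intersection theorem (Corollary~\ref{krull}).

When the stabilizers are finite, (a) is the additive content of the theorem quoted above, which is used in our proof. In that case \cite{VV} proves more: a canonical ring isomorphism, over general fields, after inverting a single integer. Our isomorphism depends on choices, and we obtain it only over $\C$ and with rational coefficients.

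\medskip
The paper is organized as follows. Section~\ref{general} introduces a category of modules over relative correspondences, in which all our isomorphisms take place, and studies the fibers of $X\to M$. In Section~\ref{finite} we deduce from \cite{VV} that an action with finite stabilizers gives a finite sum of Chow motives.

In Section~\ref{gln} we pass to $\GL_n$ and multiply $X$ by the flag variety. For a general polarization the semistable points have finite stabilizers, a device familiar from work on quantization (see \cite{Te}), and the unstable strata are handled by induction. This shows that some decomposition exists. In Section~\ref{generalcase} we compute its multiplicities, by a $K$-theoretic version of the intersection forms of de Cataldo and Migliorini \cite{dCM}. The facts on relative motives that we need are proved in the Appendix, by nilpotence arguments in the spirit of Wildeshaus \cite{Wi}.

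\section{General constructions}\label{general}

\emph{Notation.} Varieties are quasi-projective and may be reducible. Actions are assumed to admit a linearized ample line bundle; this is automatic when there is a quasi-projective good quotient. We write $K'_*$ for the $K$-theory of equivariant coherent sheaves. On a smooth variety it agrees with $K_*$, and $K$-theory with supports in a closed invariant subset is the $K'$-theory of that subset. We use the localization sequence, homotopy invariance, the projective bundle theorem and Morita equivalence from \cite{Th1} without comment.

\subsection{Correspondences and their modules}

Fix a variety $M$. Let $\cV$ be the class of smooth varieties with a projective morphism to $M$. For $Y,Y'\in\cV$ put
\[
\Corr(Y,Y')=K'_0(Y\times_MY').
\]
We regard this as $K_0$ of $Y\times Y'$ with supports, and compose by convolution. The map $\alpha\mapsto\td(Y)^{-1}\cap\tau(\alpha)$, where $\tau$ is the Riemann--Roch isomorphism of \cite[18.3]{Fu}, identifies $\Corr(Y,Y')$ with $\mathrm{CH}_*(Y\times_MY')$. By the Riemann--Roch theorem it respects composition. Thus we have the graded category of relative correspondences of Corti and Hanamura \cite{CH}, a cycle of dimension $\dim Y'-r$ having degree $r$.

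A \emph{motive} is a pair $A=(Y,p)$, with $Y\in\cV$ of pure dimension and $p$ an idempotent of degree zero. Morphisms of motives are correspondences of any degree. The dual $A^\vee$ is obtained by transposing the cycle $p$. There is a realization functor $\rho$ to constructible complexes on $M$. It sends $f\colon Y\to M$ to $Rf_*\Q$, and a morphism $A\to B$ of degree $r$ to a map $\rho(A)\to\rho(B)[2r]$; see \cite{CH}.

If $U$ is a variety \'etale over $M$, we write $Y_U=Y\times_MU$. A correspondence pulls back to $K'_0(Y_U\times_UY'_U)$, and so gives a map $K_*(Y_U)\to K_*(Y'_U)$.

A \emph{module} $E$ over $M$ consists of the following data:
\begin{enumerate}
\item a contravariant $\Q$-linear functor $Y\mapsto E(Y)$ on correspondences, whose effect on morphisms we write as $e\mapsto e\circ c$;
\item a presheaf $U\mapsto E_*(U)$ of graded vector spaces on the varieties \'etale over $M$;
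\item pairings $E(Y)\otimes K_*(Y_U)\to E_*(U)$, written $e\otimes x\mapsto e(x)$, natural in $U$ and such that $(e\circ c)(x)=e(c(x))$.
\end{enumerate}
Modules form an abelian category, with kernels, cokernels and direct sums computed termwise. The first functor extends to motives. A motive $A=(Y,p)$ defines a module $h(A)$, with $h(A)(Y')=\Hom(Y',A)$ and $h(A)_*(U)=pK_*(Y_U)$. We have $\Hom(h(A),E)=E(A)$, so $h(A)$ is projective.

Let a linear algebraic group $H$ act on a smooth variety $W$, and let $W\to M$ be invariant. We define a module $h(W,H)$ by
\[
h(W,H)(Y)=K'_0(Y\times_MW,H),\qquad h(W,H)_*(U)=K_*(W_U,H).
\]
The pairing is again convolution, which makes sense because $Y\times_MW$ is proper over $W$. This module depends only on the stack $[W/H]$ over $M$. By base change and the projection formula, the following are morphisms of modules: pullback along any morphism of such stacks, pushforward along a representable proper morphism, and multiplication by a class in $K_0(W,H)$.

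Let $Z\subseteq M$ be closed. We say that $Y\in\cV$ \emph{lies over} $Z$ if its image is contained in $Z$. An element of $h(W,H)(Y)$ is \emph{supported over} $Z$ if it comes from the preimage of $Z$. This applies in particular to correspondences. The composite of two correspondences supported over $Z$ and $Z'$ is supported over $Z\cap Z'$.

\begin{lemma}\label{support}
If $\alpha\in h(W,H)(Y)$ is supported over $Z$, then $\alpha=\alpha'\circ c$, where $c\in\Corr(Y,Y')$, $\alpha'\in h(W,H)(Y')$ and $Y'$ lies over $Z$.
\end{lemma}

\begin{proof}
Stratify the preimage $Y_Z$ by smooth varieties. Let $Y'$ be the disjoint union of projective resolutions of the closures of the strata, each an isomorphism over its stratum. By the localization sequence, pushforward from $K'_0(Y'\times_MW,H)$ to $K'_0(Y_Z\times_MW,H)$ is surjective. Pushforward along $Y'\to Y$ is composition with the class of the graph.
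\end{proof}

\begin{definition}
A variety $S\in\cV$ is \emph{thin} if it is connected and generically finite over its image in $M$. A module $E$ is \emph{of Tate type} if the following holds for every closed $Z\subseteq M$ and every $Y\in\cV$ lying over $Z$: each element of $E(Y)$ is a sum of elements $e\circ c$, where $c\in\Corr(Y,S)$, $e\in E(S)$, and $S$ is thin and lies over $Z$. A motive $A$ is \emph{admissible} if $h(A)$ and $h(A^\vee)$ are of Tate type.
\end{definition}

Direct sums and direct summands of modules of Tate type are of Tate type.

\subsection{Slices and null cones}\label{slices}

Let $X$, $G$ and $M$ be as in the Main Theorem. We use two results of Luna.

\medskip
\noindent\textbf{(L1)} \cite{Lu2} If $\sigma\subseteq G$ is reductive, then $X^\sigma\git\mathrm N_G(\sigma)\to M$ is finite. The $G$-orbit of a point of $X^\sigma$ is closed if and only if its $\mathrm N_G(\sigma)$-orbit is closed.

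\medskip
For diagonalizable $\sigma$ the centralizer has finite index in the normalizer, and can be used instead. The second result is the slice theorem \cite{Lu1}. Let $m$ be any point of the scheme $M$, with closure $Z$. Applying the slice theorem at a closed point of $Z$ in the same Luna stratum as $m$, we get the following.

\medskip
\noindent\textbf{(L2)} There are a reductive subgroup $H\subseteq G$, a representation $V$ of $H$ with $V^H=0$, an \'etale neighborhood $(U,u)$ of $m$, and an \'etale map $U\to\A^c\times V\git H$ sending $u$ into $\A^c\times\{0\}$, such that
\[
[X_U/G]\simeq U\times_{\A^c\times V\git H}[(\A^c\times V)/H].
\]
If $\Omega$ is an algebraic closure of the residue field $k(u)$, the closed orbit in $X(\Omega)$ over $u$ contains a point with stabilizer $H_\Omega$ and normal space $\Omega^c\oplus V_\Omega$. We have $\dim Z\le c$. Equality holds exactly when $m$ is a generic point of one of the finitely many Luna strata.

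\medskip
Let $\cN\subseteq V$ be the null cone. Up to nilpotents, the fiber of $[X_U/G]$ over $u$ is $[\cN/H]_{k(u)}$.

\begin{lemma}\label{null}
For every scheme $T$ of finite type over an extension field of $\C$, the external product
\[
K'_0(T)\otimes K'_0(\cN,H)\longrightarrow K'_0(T\times\cN,H)
\]
is surjective.
\end{lemma}

\begin{proof}
Take the Hesselink stratification of $\cN$ for an $H$-invariant norm on cocharacters \cite{He}, merging the strata that are permuted by $H/H^\circ$. For each stratum, including $\{0\}$, there are a subgroup $P\subseteq H$ and a $P$-stable linear subspace $V'\subseteq\cN$ with the following property. The map $H\times^PV'\to\cN$ is proper, has the closure of the stratum as its image, and is an isomorphism over the stratum. By the localization sequence, the images of the groups
\[
K'_0\bigl(T\times(H\times^PV'),H\bigr)=K'_0(T\times V',P)=K'_0(T)\otimes\R(P)
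\]
generate $K'_0(T\times\cN,H)$. These images consist of sums of external products.
\end{proof}

\begin{proposition}\label{tate}
The module $h(X,G)$ is of Tate type.
\end{proposition}

\begin{proof}
We use noetherian induction on $Z$. Let $\alpha\in h(X,G)(Y)$. We may assume that $Y$ is connected with image $Z$. Apply (L2) to the generic point $m$ of $Z$. By Lemma~\ref{null}, the pullback of $\alpha$ to the fiber over $u$ is $\sum_ic_i\boxtimes e_i$, with $c_i\in K'_0(Y_u)$ and $e_i\in K'_0(\cN,H)$.

Choose a thin $S$ with image $Z$ and function field $k(u)$. Extend $c_i$ to an element of $\Corr(Y,S)$, and $e_i$ to an element of $h(X,G)(S)$. Over $m$, the composite $e_i\circ c_i$ is the transfer of $c_i\boxtimes e_i$ from $k(u)$ to $k(m)$. Hence
\[
\alpha-[k(u):k(m)]^{-1}\sum_ie_i\circ c_i
\]
is supported over a proper closed subset of $Z$. Lemma~\ref{support} and the induction hypothesis finish the proof.
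\end{proof}

\subsection{Cartan subgroups}

Let $H$ be reductive. Following Segal \cite{Se}, we call a monogenic subgroup $\sigma\subseteq H$ a \emph{Cartan subgroup} if it has finite index in its centralizer. For connected $H$ these are the maximal tori, and for finite $H$ they are the cyclic subgroups. If $V$ is a representation with null cone $\cN$, define the ideal
\[
J(V,H)=\operatorname{im}\bigl(K'_0(\cN,H)\to K_0(V,H)=\R(H)\bigr).
\]
Part (i) below is a form of Chevalley's restriction theorem for disconnected groups. We include its proof.

\begin{lemma}\label{cartan}
{\rm(i)} There are finitely many conjugacy classes of Cartan subgroups. Restriction gives an isomorphism
\[
\R(H)\simeq\prod_\sigma\Rt(\sigma)^{\mathrm N_H(\sigma)},
\]
where $\sigma$ runs over these classes.

{\rm(ii)} The component of $J(V,H)$ in the factor indexed by $\sigma$ is nonzero if and only if $V^\sigma=0$.
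\end{lemma}

\begin{proof}
(i) After tensoring with $\C$, we must show that the map
\[
\phi\colon\coprod_\sigma\sigma^\gen/\mathrm N_H(\sigma)\longrightarrow H\git H
\]
to the adjoint quotient is an isomorphism. The points of the target are the semisimple conjugacy classes. A semisimple element $g$ and a maximal torus of $\mathrm C_H(g)$ generate a Cartan subgroup $\sigma$, with $g\in\sigma^\gen$. So $\phi$ is surjective.

Now let $g$ generate a dense subgroup of a Cartan subgroup $\sigma$. Such elements are Zariski dense in $\sigma^\gen$. We have $\mathfrak h=\operatorname{Lie}(\sigma)\oplus(1-\operatorname{Ad}g)\mathfrak h$, so the conjugation map $H\times\sigma^\gen\to H$ is smooth at $(1,g)$. Hence each component of the source of $\phi$ dominates a component of the target.

Suppose that a conjugate $hgh^{-1}$ lies in $\tau^\gen$, for a Cartan subgroup $\tau$. Then $h\sigma h^{-1}\subseteq\tau$, and the index is finite because $\sigma$ is a Cartan subgroup. Since $hgh^{-1}$ generates $\tau/\tau^\circ$, the two groups are equal. So the fiber of $\phi$ through $g$ is a single point. It follows that $\phi$ is bijective on components and birational. It is finite, because $\R(\sigma)$ is finite over $\R(H)$, as one sees by embedding $H$ in $\GL_n$. Since $H\git H$ is normal, $\phi$ is an isomorphism.

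(ii) If $V^\sigma=0$, the class $\lambda_{-1}(V^\vee)$ of the origin does not vanish at $g$. Suppose instead that $0\neq v\in V^\sigma$. The orbit of $v$ is closed by (L1), so $v\notin\cN$. A class in $K_0(V,H)$ has the same restriction to $\R(\sigma)$ at $v$ and at $0$. For a class supported on $\cN$ this restriction is therefore zero.
\end{proof}

\section{The main theorem: the case of finite stabilizers}\label{finite}

For the induction in the next section, we must allow the quotient to be projective over the base rather than equal to it.

\begin{proposition}\label{DM}
Let a reductive group $G$ act with finite stabilizers on a smooth variety $W$, with a good quotient that is projective over $M$. Then $h(W,G)$ is a finite direct sum of modules $h(A)$ with $A=A^\vee$.
\end{proposition}

\begin{proof}
The map of \cite[Section 2.2]{VV} is made of pullbacks, of the localization at the augmentation ideal, and of the projection $\R(\sigma)\to\Rt(\sigma)$. So it defines a morphism of modules
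\[
\Psi\colon h(W,G)\longrightarrow\bigoplus_\sigma\bigl(h(W^\sigma,\mathrm C_G(\sigma))_\geom\otimes\Rt(\sigma)\bigr)^{w_G(\sigma)},
\]
and it is compatible with the long exact sequences of $K$-theory with supports. Apply the theorem of Vezzosi and Vistoli to $W_U$, to $Y\times W$, and to the complement of $Y\times_MW$ in $Y\times W$. By the five lemma, $\Psi$ is an isomorphism.

By the normal basis theorem, $\Rt(\sigma)$ is free over $\Q[w_G(\sigma)]$. So each summand of the target is a finite sum of copies of $h(W^\sigma,\mathrm C_G(\sigma))_\geom$. By (L1) the action of $\mathrm C_G(\sigma)$ on $W^\sigma$ satisfies our hypotheses. It therefore suffices to treat $h(W,G)_\geom$, and we may assume that $\mathcal W=[W/G]$ is connected.

The stack $\mathcal W$ is a smooth separated Deligne--Mumford quotient stack with quasi-projective coarse space. By \cite[Theorem 1]{KV} there is a finite flat cover $f\colon Y\to\mathcal W$ by a smooth variety, and $Y$ is projective over $M$. Let $\varepsilon\in K_0(W,G)$ be the idempotent of the geometric factor, so that $h(W,G)_\geom=\varepsilon\,h(W,G)$. The classes of rank zero in $K_0(W,G)_\geom$ are nilpotent \cite[Corollary 5.2]{VV}. Hence there is $v\in\varepsilon K_0(W,G)$ with $v\cdot[f_*\mathcal O_Y]=\varepsilon$. Then
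\[
p=f^*\circ v\circ f_*
\]
is an idempotent of $h(Y)$, with image isomorphic to $h(W,G)_\geom$.

It remains to replace $p$ by a symmetric idempotent of degree zero. The scheme $D=Y\times_{\mathcal W}Y$ is finite over $Y\times Y$, and $p$ is the image of $[\mathcal O_D]\cdot\mathrm{pr}_2^*f^*v$. Moreover $D$ is a local complete intersection, with virtual tangent bundle $\mathrm{pr}_1^*T_Y+\mathrm{pr}_2^*(T_Y-f^*T_{\mathcal W})$. By \cite[Corollary 18.3.1]{Fu}, the cycle corresponding to $p$ is the image of
\[
\mathrm{pr}_2^*\bigl(\ch(f^*v)\td(T_Y-f^*T_{\mathcal W})\bigr)\cap[D].
\]
Thus $p=\beta q$, where $q=[D]/\deg f$ is symmetric of degree zero, and $\beta$ is multiplication by an element of $\mathrm{CH}^*(Y)$ with constant term $1$. The part of degree zero of the equation $p^2=p$ gives $q^2=q$, so $pq=p$. Cancelling $\beta$ in the same equation gives $qp=q$. Hence $p$ and $q$ have isomorphic images, and we take $A=(Y,q)$.
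\end{proof}

\section{The main theorem: reduction to finite stabilizers}\label{gln}

For a family $\mathcal E$ of modules, let $\Add\mathcal E$ be the class of direct summands of direct sums of members of $\mathcal E$.

\begin{proposition}\label{pure}
Let a reductive group $G$ act on a smooth variety $W$, with a good quotient that is projective over $M$. Then there are motives $A_i=A_i^\vee$ such that
\[
\Add\{h(W,G)\}=\Add\{h(A_i)\}_i .
\]
In particular $h(W,G)$ is projective.
\end{proposition}

\begin{proof}
We use induction on the largest dimension $d$ of a stabilizer. The case $d=0$ is Proposition~\ref{DM}, so let $d>0$. Choose an embedding $G\subseteq\GL_n$. Replacing $W$ by $\GL_n\times^GW$ changes neither the stack nor the quotient, so we may assume $G=\GL_n$. Let $T\subseteq B$ be a maximal torus and a Borel subgroup, and put $W'=W\times G/B$. By the projective bundle theorem, $h(W',G)$ is a sum of $n!$ copies of $h(W,G)$. We may therefore work with $h(W',G)$.

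\medskip
(a) \emph{The semistable locus.} Only finitely many subtori occur as identity components $T_x^\circ$ of stabilizers of points $x\in W'$. Choose a character $\chi$ of $T$ that defines an ample line bundle on $G/B$, and such that no Weyl conjugate of $\chi$ is trivial on any nontrivial $T_x^\circ$. Let $W'_0$ be the semistable locus for the pullback $\mathcal L$ of this bundle, relative to $W\git G$. It has a good quotient that is projective over $M$.

The stabilizers in $W'_0$ are finite. Otherwise some closed orbit in $W'_0$ has an infinite reductive stabilizer, and so contains a point $x$ with $T_x^\circ\ne1$. Every component of the fixed locus of $T_x^\circ$ in $G/B$ contains a $T$-fixed point. So $T_x^\circ$ acts on $\mathcal L_x$, up to sign, through a Weyl conjugate of $\chi$. All invariant sections of positive powers of $\mathcal L$ then vanish at $x$, a contradiction. Thus Proposition~\ref{DM} applies to $W'_0$.

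\medskip
(b) \emph{The unstable strata.} We use the Kempf--Ness stratification (\cite[\S\S12--13]{Ki}, \cite[Section 2.1]{HL}). It is constructed over affine open subsets of $W\git G$, and the strata glue because they are defined by optimal cocharacters. We obtain invariant open subsets
\[
W'_0\subset W'_1\subset\dots\subset W'_r=W'
\]
whose successive differences $S_j=W'_j\setminus W'_{j-1}$ are smooth and have the following description. There is a nontrivial cocharacter $\lambda_j$, with parabolic subgroup $P_j$ and centralizer $L_j$. There is an open subset $Z_j\subseteq(W')^{\lambda_j}$, which is the semistable locus of a union of components for a shifted linearization of $L_j$. Then $S_j=G\times^{P_j}Y_j$, where $Y_j\to Z_j$ is the attracting set. Along $Z_j$, the weights of $\lambda_j$ on the normal bundle $N_j$ of $S_j$ are nonzero and of one sign. By (L1), the good quotient $Z_j\git L_j$ is projective over $M$.

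The map $Y_j\to Z_j$ is a tower of equivariant torsors under vector bundles. So restriction gives an isomorphism $h(S_j,G)\simeq h(Z_j,L_j)$. By the self-intersection formula (\cite[Theorem 2.1]{VV2}, whose proof also applies with supports), the composite
\[
h(Z_j,L_j)\simeq h(S_j,G)\longrightarrow h(W'_j,G)\longrightarrow h(Z_j,L_j)
\]
of pushforward and restriction is multiplication by $\lambda_{-1}(N_j^\vee)$. The module $h(Z_j,L_j)$ is the direct sum of its weight spaces for $\lambda_j$. The class $\lambda_{-1}(N_j^\vee)$ is $1$ plus terms whose weights are nonzero and of one sign, so the composite is injective. The localization sequences therefore give short exact sequences of modules
\begin{equation}\label{ses}
0\longrightarrow h(Z_j,L_j)\longrightarrow h(W'_j,G)\longrightarrow h(W'_{j-1},G)\longrightarrow0 .
\end{equation}

\medskip
(c) \emph{Lowering the dimension.} Choose a character $\theta$ of $L_j$ with $\theta(\lambda_j(t))=t^e$ and $e>0$. Put $L'_j=\ker\theta$, so that $L_j=(L'_j\times\Gm)/\mu_e$. An $L_j$-equivariant sheaf of weight $a$ on $Z_j$ is the same as an $L'_j$-equivariant sheaf on which $\mu_e$ acts with weight $a$. The same holds after any base change on $M$. Hence
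\[
\Add\{h(Z_j,L_j)\}=\Add\{h(Z_j,L'_j)\}.
\]
The group $L'_j$ is reductive and has the same quotient of $Z_j$ as $L_j$. Its stabilizers have dimension less than $d$. By induction the proposition holds for $h(Z_j,L'_j)$, and so for $h(Z_j,L_j)$.

In particular $h(W'_0,G)$ and all the $h(Z_j,L_j)$ are projective. The sequences \eqref{ses} thus split one after the other, and $h(W',G)$ is the direct sum of these modules.
\end{proof}

In the Appendix we attach to a point $m\in M$ and an irreducible Galois representation $L$ of $k(m)$ at most one motive $P(m,L)$, called an \emph{intersection motive}.

\begin{corollary}\label{exists}
In the situation of the Main Theorem, $h(X,G)$ is a direct sum of modules $h(P(m_i,L_i))$.
\end{corollary}

\begin{proof}
By Proposition~\ref{tate}, the motives $A_i$ that Proposition~\ref{pure} gives for $W=X$ are admissible. Apply Proposition~\ref{IC}(i) and Corollary~\ref{KS}(ii).
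\end{proof}

\section{The main theorem: the general case}\label{generalcase}

Let $X$, $G$ and $M$ be as in the Main Theorem. It remains to find the pairs $(m_i,L_i)$.

\subsection{The multiplicities}

Fix $m\in M$, with closure $Z$. Let $\Omega$ be an algebraic closure of $k(m)$, with Galois group $\Gamma_m$, and let $\bar m$ be the corresponding geometric point. For a module $E$ put
\[
\Phi_m(E)=\varinjlim_U\ \ker\bigl(E_0(U)\to E_0(U\setminus Z_U)\bigr),
\]
where $U$ runs over the \'etale neighborhoods of $\bar m$. This is a representation of $\Gamma_m$, and $\Phi_m$ commutes with direct sums.

If $S$ is thin with image $Z$, then $\Phi_m(h(S))=K_0(S_{\bar m})$. Consequently $\Phi_m(h(P(m,L)))=L$. Also $\Phi_m(h(P(m',L')))=0$ if $m$ is not in the closure of $m'$. For the remaining case we have the following.

\begin{lemma}\label{kill}
Let $P=P(m',L')$, where the closure of $m'$ strictly contains $Z$. If $S'$ is thin with image $Z$, every morphism $\varphi\colon P\to S'$ induces zero on $\Phi_m$.
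\end{lemma}

\begin{proof}
Write $P=(Y,p)$. By the localization sequence, an element $x\in\Phi_m(h(P))$ comes from a class in $K'_0(Y_u)$, for some finite extension $k(u)\subset\Omega$ of $k(m)$. Choose a thin $S$ with image $Z$ and function field $k(u)$, and extend this class to $a\in\Corr(S,Y)$. Then $x$ is the image under $pa$ of the characteristic function of a point of $S_{\bar m}$. By the definition of an intersection motive, $\varphi pa$ is supported over a proper closed subset of $Z$. So $\varphi(x)=0$.
\end{proof}

Write $\Phi_m=\Phi_m(h(X,G))$, and take $H$, $V$, $c$ and $(U,u)$ as in (L2). Shrinking $U$, we may assume that $Z_U$ is smooth and irreducible. The origin of $V$ then defines a morphism $\iota\colon Z_U\times BH\to[X_U/G]$. Restriction along $\iota$ at $\bar m$ gives a map
\[
\iota^*\colon\Phi_m\longrightarrow\R(H).
\]

\begin{proposition}\label{mult}
{\rm(i)} If $\dim Z<c$, then $\Phi_m=0$. If $\dim Z=c$, then $\iota^*$ is injective, with image $J(V,H)$.

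{\rm(ii)} In Corollary~\ref{exists}, the functor $\Phi_m$ vanishes on the summands with $m_i\ne m$. Hence $\bigoplus_{m_i=m}L_i\simeq\Phi_m$.
\end{proposition}

\begin{proof}
(i) By the localization sequence, $\Phi_m$ is a quotient of $K'_0(\cN_\Omega,H)$. By Lemma~\ref{null} it is a quotient of $K'_0(\cN,H)$. Let $Z'\subseteq\A^c$ be the closure of the image of $u$. The element of $\Phi_m$ defined by $e\in K'_0(\cN,H)$ is the pullback of
\[
[\mathcal O_{Z'}]\boxtimes e\in K_0(\A^c\times V,H).
\]
If $Z'\ne\A^c$, this class is zero. If $Z'=\A^c$, it is the pullback of the image of $e$ in $\R(H)$, and $\iota^*$ recovers that image.

(ii) Let $P=(Y,p)$ be a summand whose support strictly contains $Z$. Its inclusion in $h(X,G)$ is given by a class $\kappa\in K'_0(Y\times_MX,G)$. Choose a thin $S'$ with image $Z$ that contains $Z_U$ as a dense open subset. The pullback of $\kappa$ along $\iota$ lies in $K'_0(Y\times_MZ_U)\otimes\R(H)$, and extends to an element of $\Corr(Y,S')\otimes\R(H)$. By base change and Lemma~\ref{kill}, $\iota^*$ vanishes on $\Phi_m(h(P))$. So this group is zero by (i).
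\end{proof}

\begin{corollary}\label{IKexists}
If $M$ is irreducible with generic point $\eta$, then $P(\eta,\Q)$ exists.
\end{corollary}

\begin{proof}
The class of $\mathcal O_X$ is a nonzero invariant element of $\Phi_\eta$.
\end{proof}

We define $\IK_*(M)=h(P(\eta,\Q))_*(M)$. By Proposition~\ref{IC}(ii), it depends up to isomorphism only on the variety $M$.

\begin{remark}
Suppose that the stabilizers are finite. The motive $(Y,q)$ in the proof of Proposition~\ref{DM} is admissible, and its realization is the constant sheaf on $M$, which is indecomposable. So it is $P(\eta,\Q)$, and $\IK_*(M)=K_*(X,G)_\geom$. In particular $\IK_*(M)=K_*(M)$ for smooth $M$.
\end{remark}

\subsection{Proof of the Main Theorem}

Let $(\sigma,F)$ be an essential sector, and let $m\in M$ be the image of the generic point of $M_{\sigma,F}$. We then say that the sector \emph{lies at} $m$. Corollary~\ref{IKexists}, applied to the action of $C_{\sigma,F}$ on $F$, gives a motive over $M_{\sigma,F}$. Let $P_{\sigma,F}$ be the same motive regarded over $M$.

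Let $L_{\sigma,F}$ be the space of $\Q$-valued functions on the finite set of points of $M_{\sigma,F}(\Omega)$ over $\bar m$. It has commuting actions of $\Gamma_m$ and $w_{\sigma,F}$. By Lemma~\ref{push}, $P_{\sigma,F}$ is the sum of the intersection motives of the irreducible constituents of $L_{\sigma,F}$. So the map
\[
\End(P_{\sigma,F})\longrightarrow\End_{\Gamma_m}(L_{\sigma,F})
\]
is surjective with nilpotent kernel. A finite group has no higher cohomology with coefficients in a $\Q$-vector space. Hence the action of $w_{\sigma,F}$ lifts to $P_{\sigma,F}$, uniquely up to conjugation. This defines its action on $\IK_*(M_{\sigma,F})$.

Part (a) of the Main Theorem follows by evaluating the next isomorphism on $M$, or on a variety \'etale over $M$.

\begin{theorem}\label{main}
The set $\mathcal C(X,G)$ is finite, and there is an isomorphism of modules over $M$
\[
h(X,G)\simeq\bigoplus_{(\sigma,F)\in\mathcal C(X,G)}\bigl(h(P_{\sigma,F})\otimes\Rt(\sigma)\bigr)^{w_{\sigma,F}} .
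\]
\end{theorem}

\begin{proof}
Both sides are direct sums of modules $h(P(m,L))$, by Corollaries~\ref{exists} and~\ref{KS}(ii). In view of Proposition~\ref{mult}(ii), we must show that for each $m$ the representation $\Phi_m$ is isomorphic to
\[
\Lambda_m^0=\bigoplus_{(\sigma,F)\text{ lying at }m}\bigl(L_{\sigma,F}\otimes\Rt(\sigma)\bigr)^{w_{\sigma,F}} .
\]

\medskip
(a) \emph{A ring of characters.} Let $O\subseteq X(\Omega)$ be the closed orbit over $\bar m$. Consider the pairs $(\sigma,x)$, where $\sigma\subseteq G$ is monogenic, $x\in O$, and $\sigma_\Omega$ is a Cartan subgroup of the stabilizer of $x$. Let $\Lambda_m$ be the ring of families $f(\sigma,x)\in\Rt(\sigma)$ that are compatible with conjugation by $G(\Omega)$. The group $\Gamma_m$ acts on $\Lambda_m$ through its action on $O$. Taking the fiber of a class at $x$, as a virtual representation of $\sigma$, gives a $\Gamma_m$-equivariant map $\Phi_m\to\Lambda_m$.

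We describe $\Lambda_m$ in two ways. First, $O=G(\Omega)/H(\Omega)$. By rigidity, the conjugacy classes of diagonalizable subgroups of $H$, and the automorphisms induced by their normalizers, are the same over $\Omega$ and over $\C$. So Lemma~\ref{cartan}(i) gives
\begin{equation}\label{first}
\Lambda_m=\prod_\sigma\Rt(\sigma)^{\mathrm N_H(\sigma)}=\R(H).
\end{equation}
Under this identification the map $\Phi_m\to\Lambda_m$ is $\iota^*$.

Second, sort the pairs $(\sigma,x)$ by the component $F$ of $X^\sigma$ containing $x$. By (L1), $F(\Omega)\cap O$ is the union of the closed $C_{\sigma,F}$-orbits over $\bar m$. Hence $\Lambda_m$ is a product over the classes of essential sectors. The factor of $(\sigma,F)$ is the ring of $w_{\sigma,F}$-equivariant $\Rt(\sigma)$-valued functions on the stable points of $M_{\sigma,F}(\Omega)$ over $\bar m$. Here a point is called stable if its closed orbit has finite stabilizer in $C_{\sigma,F}/\sigma$. The stable points form a dense open subset of $M_{\sigma,F}$. So the factors of the sectors lying at $m$ make up exactly $\Lambda_m^0$.

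\medskip
(b) \emph{The factors lying at $m$.} Let $\sigma$ be a Cartan subgroup of $H$, and let $x\in O$ be the point given by (L2). Taking $\sigma$-invariants in the tangent space $(\mathfrak g/\mathfrak h\oplus\C^c\oplus V)_\Omega$ at $x$, we find
\[
\dim M_{\sigma,F}=\dim F-\dim(C_{\sigma,F}/\sigma)=c+\dim V^\sigma .
\]
The map $M_{\sigma,F}\to M$ is finite and its image contains $m$. So the sector lies at $m$ if and only if $\dim Z=c$ and $V^\sigma=0$. There are finitely many points $m$ with $\dim Z=c$, and each has finitely many classes of Cartan subgroups. Therefore $\mathcal C(X,G)$ is finite.

\medskip
(c) \emph{Comparison of the two representations.} Combine (b) with Proposition~\ref{mult}(i) and Lemma~\ref{cartan}(ii). We find that $\Phi_m$ is identified with a $\Gamma_m$-stable ideal of $\Lambda_m^0$. By \eqref{first} this ring is a finite product of domains, and the ideal is nonzero in each factor. So it contains a nonzerodivisor.

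The group $\Gamma_m$ acts on $\Lambda^0_m$ by ring automorphisms, through a finite quotient. The product of the conjugates of a nonzerodivisor in $\Phi_m$ is an invariant nonzerodivisor. Multiplication by it embeds $\Lambda_m^0$ equivariantly in $\Phi_m$. Thus each of these two representations of a finite group embeds in the other. Every irreducible representation has the same multiplicity in both, and they are isomorphic.
\end{proof}

\begin{proof}[Proof of part {\rm(b)} of the Main Theorem]
Let $(\sigma,F)$ lie at $m$. Evaluate the elements of $\Phi_m\subseteq\Lambda_m^0$ at a point of $M_{\sigma,F}(\Omega)$ over $\bar m$, and let $J_{\sigma,F}\subseteq\Rt(\sigma)$ be the set of values. It is the image of $J(V,H)$. It does not depend on the point, because $\Gamma_m$ permutes these points transitively. So it is stable under $w_{\sigma,F}$. An ideal in a finite product of rings is the product of its projections. Therefore
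\[
\Phi_m=\bigoplus_{(\sigma,F)\text{ lying at }m}\bigl(L_{\sigma,F}\otimes J_{\sigma,F}\bigr)^{w_{\sigma,F}},
\]
compatibly with the actions of both $\Gamma_m$ and $\R(G)$.

By Proposition~\ref{mult}(ii) and Corollary~\ref{KS}(i), these identifications lift to an isomorphism
\[
\theta\colon\bigoplus_{(\sigma,F)}\bigl(h(P_{\sigma,F})\otimes J_{\sigma,F}\bigr)^{w_{\sigma,F}}\longrightarrow h(X,G).
\]
For $a\in\R(G)$, the morphism $a\theta-\theta a$ induces zero on every $\Phi_m$. The filtration of Corollary~\ref{KS}(iii) is preserved by all morphisms, in particular by $\R(G)$, and $a\theta-\theta a$ raises it by one step. So $\gr\theta$ is $\R(G)$-linear.
\end{proof}

\subsection{Final remarks}

Our first consequence is an algebraic $K$-theory counterpart of the formula of Meinhardt and of Mozgovoy and Reineke for cohomology, recalled in \cite[Section 1.1]{BDIKP}.

\begin{corollary}\label{bundles}
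Let $\mathcal M(r,d)$ be the stack of semistable vector bundles of rank $r$ and degree $d$ on a smooth projective curve of genus at least $2$, and let $M(r,d)$ be its moduli space. Then
\[
K_*(\mathcal M(r,d))\simeq\bigoplus\Bigl(\IK_*\bigl(M(r_1,d_1)\times\dots\times M(r_l,d_l)\bigr)\otimes\Q[t_1^{\pm1},\dots,t_l^{\pm1}]\Bigr)^{w}.
\]
The sum is over the unordered decompositions $(r,d)=\sum(r_i,d_i)$ with $r_i>0$ and $d_i/r_i=d/r$, and $w$ is the group permuting equal terms.
\end{corollary}

\begin{proof}
The stack is $[X/\GL_N]$ for a smooth open subset $X$ of a Quot scheme, with good quotient $M(r,d)$. Closed orbits correspond to polystable bundles, whose automorphism groups are products of general linear groups. A Cartan subgroup of such a group is a maximal torus $\Gm^l$, that is, a decomposition of the bundle into $l$ stable summands. For the corresponding sector, $[F/C_{\sigma,F}]=\prod\mathcal M(r_i,d_i)$. These stacks are connected and contain stable bundles, so every decomposition of $(r,d)$ occurs exactly once.
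\end{proof}

The next consequence takes the place of the nilpotence statement \cite[Corollary 5.2]{VV}.

\begin{corollary}\label{krull}
Every associated prime of the $\R(G)$-module $K_*(X,G)$ is the kernel of $\R(G)\to\Rt(\sigma)$ for some essential sector $(\sigma,F)$. If an ideal $\mathfrak a\subset\R(G)$ generates a proper ideal in each of these rings $\Rt(\sigma)$, then
\[
\bigcap_k\mathfrak a^kK_*(X,G)=0.
\]
In particular, if the closed orbits have connected stabilizers, then $K_*(X,G)$ embeds in its completion at the augmentation ideal.
\end{corollary}

\begin{proof}
Each graded piece $Q$ in part (b) of the Main Theorem embeds in a direct sum of copies of the noetherian domains $\Rt(\sigma)$. This proves the first statement, and shows that $\bigcap_k\mathfrak a^kQ=0$.

Decomposing $\gr\IK_*(M_{\sigma,F})$ under $w_{\sigma,F}$ shows that $Q$ is a direct sum of copies of finitely many finitely generated $\R(G)$-modules. By the Artin--Rees lemma, the inverse system $\operatorname{Tor}_1(Q,\R(G)/\mathfrak a^k)$ is essentially zero. So in any extension $0\to E'\to E\to Q\to0$, the $\mathfrak a$-adic topology of $E$ induces that of $E'$. The second statement follows by induction along the filtration. In the last case every $\sigma$ is a torus, and the augmentation ideal satisfies the hypothesis.
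\end{proof}

We do not know the right statement in characteristic $p$, where \cite{VV} shows that infinitesimal subgroups must be taken into account. For these (L1) fails. Let $p$ be odd and let $\mathrm{SL}_2$ act on the Frobenius twist $V$ of its standard representation. The subgroup $\mu_p$ of the diagonal torus $T$ fixes $V$ and has centralizer $T$, but $V\git T=\A^1$ is not finite over the point $V\git\mathrm{SL}_2$.

\section{Appendix: Intersection motives}

This Appendix uses only Section~2.1. Let $M$ be a variety of dimension $n$.

Let $m\in M$ have closure $Z$. The category of motives \emph{at $m$} is the quotient by the morphisms supported over closed subsets not containing $m$. If $S$ and $S'$ are thin with image $Z$, the morphisms from $S$ to $S'$ at $m$ have degree zero and form the group
\[
K'_0\bigl(k(S)\otimes_{k(m)}k(S')\bigr)=\Hom_{\Gamma_m}\bigl(K_0(S_{\bar m}),K_0(S'_{\bar m})\bigr).
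\]
So the direct summands of such objects at $m$ can be identified with representations of finite quotients of the Galois group $\Gamma_m$.

A \emph{test} over an irreducible closed subset $Z'\subseteq M$ is a pair of morphisms $a\colon S\to A$ and $b\colon B\to S'$, where $S$ and $S'$ are thin with image $Z'$. It \emph{detects} a morphism $f\colon A\to B$ if $bfa$ is nonzero at the generic point of $Z'$. A morphism is \emph{negligible} if no test detects it. The negligible morphisms form a two-sided ideal $\mathfrak r$.

\begin{lemma}\label{nil}
A composite of $2^{n+1}-1$ negligible morphisms between admissible motives is zero.
\end{lemma}

\begin{proof}
Work with admissible motives, and let $I_d$ be the ideal of morphisms supported over a closed subset of dimension at most $d$. By Lemma~\ref{support} and admissibility, an element of $I_d$ is a sum of morphisms that factor through thin varieties of dimension at most $d$.

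Let $a\colon S\to A$ and $b\colon B\to S'$ involve two such varieties, and let $f\colon A\to B$ be negligible. Then $bfa$ is supported over a subset of dimension less than $d$. This is clear if $S$ and $S'$ have different images, and otherwise it is the definition of negligible. Hence $I_d\,\mathfrak r\,I_d\subseteq I_{d-1}$. Since $I_n$ contains the identities, induction gives $\mathfrak r^{2^j-1}\subseteq I_{n-j}$. Finally $I_{-1}=0$.
\end{proof}

\begin{definition}
Let $L$ be an irreducible representation of a finite quotient of $\Gamma_m$. An \emph{intersection motive} $P(m,L)$ is an admissible motive $P$ such that
\begin{enumerate}
\item the identity of $P$ is supported over the closure $Z$ of $m$;
\item at $m$, the motive $P$ is isomorphic to $L$ by a homogeneous isomorphism;
\item the identity of $P$ is not detected by any test over a proper subset of $Z$.
\end{enumerate}
\end{definition}

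\begin{proposition}\label{IC}
{\rm(i)} Every admissible motive is a finite direct sum of intersection motives.

{\rm(ii)} A morphism $P(m,L)\to P(m',L')$ is an isomorphism if $m=m'$ and it is nonzero at $m$. Otherwise it is negligible. In particular, $P(m,L)$ is unique up to isomorphism when it exists.

{\rm(iii)} The realization of $P(m,L)$ is a shift of the intersection complex $\mathrm{IC}(Z,L)$.
\end{proposition}

\begin{proof}
(i) Let $A\ne0$ be admissible. By Lemma~\ref{nil}, some test $(a,b)$ detects its identity. Choose one over a set $Z$ of smallest dimension $d$, with generic point $m$. Replacing $a$ and $b$ by suitable components, we may assume that they are homogeneous. By the choice of $d$, every endomorphism of $A$ lying in $I_{d-1}$ is negligible.

By semisimplicity there is $c\in\Corr(S',S)$ of degree zero such that $u=cba$ is, at $m$, an idempotent with irreducible image $L$. The endomorphism $e=aucb$ of $A$ has degree zero, and
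\[
e^2-e=a(u^3-u)cb
\]
is supported over a proper closed subset of $Z$. So $e^2-e$ is nilpotent. Hence there is an idempotent $e'$, a polynomial in $e$ without constant term, that is congruent to $e$ modulo $e^2-e$.

Let $P$ be the image of $e'$. It satisfies (1) because $e'$ factors through $S$. It satisfies (2) by means of $au$ and $ucb$, and (3) by the choice of $d$. Since $\rho(P)\ne0$, we conclude by induction on the total length of the perverse cohomology of $\rho(A)$.

(ii) By (1) and (3), a test can detect the morphism only if $m=m'$ and the test is over the closure of $m$. This proves the second statement. If the morphism is nonzero at $m=m'$, it is invertible at $m$. Lift its inverse. Both composites then differ from the identity by negligible morphisms, so they are invertible by Lemma~\ref{nil}.

(iii) Write $P=(Y,p)$. By the decomposition theorem \cite{BBD}, $\rho(P)$ is a sum of shifted simple perverse sheaves. We must exclude a summand with support $Z'\subsetneq Z$. Let $i$ be the inclusion of $Z'$, and let $g\colon\widetilde Y\to Y$ be a resolution of the preimage of $Z'$.

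If such a summand exists, the map $i^!\rho(P)\to i^*\rho(P)$ is nonzero at a general point $z\in Z'$. It gives a nonzero morphism of mixed Hodge structures from the homology of the fiber $Y_z$ to its cohomology. With the usual twists, the source has weights at least $w$ and the target has weights at most $w$, for some $w$ in each degree. By \cite[8.2.4, 8.2.5]{De}, the part of weight $w$ of the source comes from $\widetilde Y_z$, and that of the target injects into the cohomology of $\widetilde Y_z$. So $\rho(g^*pg_*)$ is nonzero at $z$.

On the other hand $P$ and $P^\vee$ are of Tate type. Hence $pg_*$ and $g^*p$ are sums of morphisms factoring through thin varieties lying over $Z'$. By (3), $g^*pg_*$ is supported over a proper closed subset of $Z'$. This is a contradiction.
\end{proof}

Let $E=\bigoplus_ih(P(m_i,L_i))$ be an arbitrary direct sum. Write $\overline E$ for the family of representations $\bigl(\bigoplus_{m_i=m}L_i\bigr)_{m\in M}$. A morphism $\theta$ between two such sums is a matrix with finitely many nonzero entries in each column. The entries between summands with the same $m$ define a morphism $\bar\theta$. By Proposition~\ref{IC}(ii), the assignment $\theta\mapsto\bar\theta$ is a full functor, and its kernel consists of the matrices with negligible entries.

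\begin{corollary}\label{KS}
{\rm(i)} A morphism $\theta$ is an isomorphism if and only if $\bar\theta$ is.

{\rm(ii)} Every direct summand of $E$ is a direct sum of modules isomorphic to some of the $h(P(m_i,L_i))$.

{\rm(iii)} There is a finite decreasing filtration of $E_*(M)$, functorial in $E$ and compatible with direct sums, such that $\theta(\Fil^j)\subseteq\Fil^{j+1}$ whenever $\bar\theta=0$.
\end{corollary}

\begin{proof}
The kernel of $\theta\mapsto\bar\theta$ is nilpotent, because the bound in Lemma~\ref{nil} is uniform. This gives (i).

Let $e$ be an idempotent of $E$. Decompose the image and the kernel of $\bar e$ into irreducible representations. By (i) this decomposition lifts to one of $E$. Then $e$ agrees with a coordinate projection modulo a nilpotent ideal, so the two idempotents are conjugate. This gives (ii).

For (iii), let $\Fil^j$ be spanned by the elements $(\alpha\circ r_1\circ\dots\circ r_j)(x)$. Here $r_k\colon A_k\to A_{k-1}$ are negligible morphisms between admissible motives, $\alpha\in E(A_0)$, and $x\in h(A_j)_*(M)$. The stated properties follow from this definition and Lemma~\ref{nil}.
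\end{proof}

\begin{lemma}\label{push}
Let $\nu\colon M'\to M$ be finite and let $P=P(m',L')$ be an intersection motive over $M'$. Regarded over $M$, it is the direct sum of the motives $P(\nu(m'),L)$, where $L$ runs over the irreducible constituents, with multiplicity, of the representation induced from $L'$.
\end{lemma}

\begin{proof}
Write $P=(Y,p)$, and let $Y_0\in\cV$ lie over a closed subset $Z\subseteq M$. Apply the construction of Lemma~\ref{support} to the second factor. It shows that a morphism $Y_0\to P$ factors through $pg_*\colon Y'\to P$, for a morphism $g\colon Y'\to Y$ with $Y'$ lying over $\nu^{-1}(Z)$. Now $pg_*$ is a correspondence over $M'$. So it is a sum of morphisms factoring through thin varieties lying over $\nu^{-1}(Z)$, and these are also thin over $M$.

The same argument applies to $P^\vee$, so $P$ is admissible over $M$. The finite direct image of an intersection complex is the intersection complex of the induced local system. We conclude by Proposition~\ref{IC}(i) and (iii).
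\end{proof}

\end{document}
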